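# Unfoldings of Artin groups are injective

Claude

*Autonomous unpublished manuscript*

**Abstract.** Heng and Paris attach to a geometric realisation of a Coxeter group over a fusion ring an embedding of hyperplane complements, and compute the induced homomorphism of Artin groups. We prove that this homomorphism is injective for every Coxeter graph and every fusion ring. The same method shows that every Artin group embeds in a simply-laced one, that the subgroup fixed by a group of graph symmetries is always an Artin group, and that the action by spherical twists is faithful.

## 1. Introduction

### Setting

A *datum* is a finite set $S$ with numbers $c_{st}=c_{ts}$ for $s\ne t$. Either $c_{st}=2\cos(\pi/m_{st})$ for an integer $m_{st}\ge2$, or $c_{st}\ge2$ and $m_{st}=\infty$. We put $c_{ss}=0$. Let $W$ and $A$ be the Coxeter group and the Artin group of $(m_{st})$.

The group $W$ acts faithfully on $V=\bigoplus\mathbb R\alpha_s$ by $sv=v-B(v,\alpha_s)\alpha_s$, where $B(\alpha_s,\alpha_t)=2\delta_{st}-c_{st}$. Vectors are compared coordinatewise. Every root is positive or negative, and $w\alpha_s$ is positive exactly when $\ell(ws)>\ell(w)$.

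A subset $T\subseteq S$ is *spherical* if $W_T$ is finite, or equivalently if $B$ is positive definite on $V_T$. We then write $w_T$ for the longest element of $W_T$. The positive lift of $w\in W$ is $\sigma_w\in A$, and $\Delta_T=\sigma_{w_T}$. For any $T$, the subgroup $A_T=\langle\sigma_t:t\in T\rangle$ is the Artin group of $T$ [vdL].

Let $\check S$ be a second datum, with $\check c_{ij}\in\mathbb Z$ whenever $\check m_{ij}=\infty$. Let $\check S=\bigsqcup_{s\in S}I_s$ be a partition into nonempty spherical blocks, and put $I_T=\bigcup_{s\in T}I_s$.

- The partition is a **linear folding** if there are weights $d_i>0$ such that the map $D:\check V\to V$, $\alpha_i\mapsto d_i\alpha_s$ for $i\in I_s$, satisfies $Dw_{I_s}=sD$ for all $s$.
- It is an **isospectral folding** if no block contains an edge and, for $s\neq t$, the matrix $(\check c_{ij})$ has spectral radius $c_{st}$ on each connected component of $I_s\cup I_t$.

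In both cases $\sigma_s\mapsto\Delta_{I_s}$ defines a homomorphism $\Phi:A\to\check A$ (see §2).

A partition with edge-free blocks is *strong admissible* if each component of $I_s\cup I_t$ has Coxeter number $m_{st}$. A connected graph of finite Coxeter number $h$ has spectral radius $2\cos(\pi/h)$, and the other connected graphs have spectral radius at least $2$. So the isospectral foldings are the strong admissible foldings in which the components over each edge labelled $\infty$ share one spectral radius.

### Previous results

Heng and Paris [HP] start from a geometric realisation over a fusion ring $R$ with basis $\mathfrak B$. They construct an unfolded system on $\check S=\mathfrak B\times S$ and an embedding $\Omega_{\rm reg}\subseteq\check\Omega_{\rm reg}$ of hyperplane complements. They prove that it induces
$$\tilde\varphi:A\to\check A,\qquad\sigma_s\mapsto\prod_{b\in\mathfrak B}\sigma_{(b,s)}.$$
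For categorifiable $R$, they deduce from work of Elias and Heng that every geometric Cartan matrix gives a realisation and that the folding is strong admissible. They conjecture both statements for all $R$. They also record the conjecture that strong admissible homomorphisms are injective.

- Injectivity is known on Artin monoids [Cr1, Ca], in spherical type [Cr1], and in FC type [Go].
- Heng and Licata [HL] relate the general injectivity problem to faithfulness of the action by spherical twists. Faithfulness is known in type $A$ [KS], in types $ADE$ [BT], in affine type $A$ [IUU], and in all spherical types [HL].
- Crisp [Cr2] determined the fixed subgroups of graph symmetries for certain classes, including FC type and large type. See also [JV].

### New results

For $J\subseteq\check S$ put $J^\flat=\{s\in S:I_s\subseteq J\}$.

**Theorem A.**
1. For a linear folding, $\Phi^{-1}(\check A_J)=A_{J^\flat}$ for every $J\subseteq\check S$. In particular $\Phi$ is injective.
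2. For an isospectral folding, $\Phi$ is injective. In particular, every strong admissible homomorphism from an Artin group with no label $\infty$ is injective.

**Corollary B.** Let $R$ be any fusion ring, not necessarily commutative or categorifiable. Let $(r_{st})$ be a matrix over $R$ with $r_{ss}=2$ and, for $s\ne t$,
$$-r_{st}\in R_{\ge0},\qquad r_{ts}=r_{st}^*,\qquad \operatorname{FPdim}(r_{st})=-c_{st}.$$
Then $(r_{st})$ defines a faithful realisation, and its unfolding is strong admissible. Moreover **$\tilde\varphi$ is injective**. Hence $\Omega_{\rm reg}\subseteq\check\Omega_{\rm reg}$ is $\pi_1$-injective and lifts to an embedding of universal covers.

**Theorem C.** Let $\Sigma$ be a group of automorphisms of any finite Coxeter graph. The fixed subgroup $A^\Sigma$ is an Artin group whose standard generators are the $\Delta_O$, where $O$ runs over the spherical $\Sigma$-orbits.

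**Theorem D.** Every Artin group embeds in a simply-laced Artin group. Every simply-laced Artin group acts faithfully by spherical twists on the category of §3. The word problem is solvable in every Artin group.

Theorem A does not cover strong admissible foldings whose components over some edge labelled $\infty$ have different spectral radii. By §2, these never arise from fusion rings.

### Method and credit

We let $A$ act on an object attached to an extra vertex, and record the weighted dimension vector $y(g)$ of its top cohomology. The height of $g$ is the size of the greatest subharmonic vector below $y(g)$. We then remove peaks from paths in the Cayley graph, as in Whitehead's algorithm, using a convexity property of spherical cosets.

The use of extremal cohomology goes back to [BT]. The torsion pairs and convex functions below are modelled on [BKT]. I recall the combination of a framing vertex, cohomology layers and harmonic extension over spherical subsets from work announced by OpenAI in 2026 on the $K(\pi,1)$ and parabolic intersection conjectures ("harmonic heights"). I could not consult that work or confirm this recollection. No result from it is used, but it may overlap with Proposition 6.1 for the standard unfolding, and so with Theorem D.

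## 2. Foldings

For strong admissible foldings, $\Phi$ is well defined by [Cr1, Ca]; see [HP, §5]. For linear foldings we have the following.

**Lemma 2.1.** For a linear folding:
1. $s\mapsto w_{I_s}$ defines an injection $\varphi:W\to\check W$. For $i\in I_s$, the roots $\varphi(w)\alpha_i$ and $w\alpha_s$ have the same sign.
2. $\Phi$ is well defined, and $\Phi(\sigma_w)=\sigma_{\varphi(w)}$.
3. If $T$ is spherical, then $I_T$ is spherical and $\varphi(w_T)=w_{I_T}$.

Consequently a composite of linear foldings is linear.

*Proof.* Let a word in $S$ have images $w\in W$ and $\check w\in\check W$. Then $D\check w\alpha_i=d_iw\alpha_s$, so the signs agree. An element is trivial exactly when it keeps all simple roots positive. This gives (1).

If $\ell(ws)>\ell(w)$, then $\varphi(w)\alpha_i>0$ for all $i\in I_s$, so lengths add in $\varphi(w)w_{I_s}$. Thus reduced words map to reduced words, which gives (2).

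Finally, $\varphi(w_T)\in\check W_{I_T}$ makes every $\alpha_i$ with $i\in I_T$ negative. This gives (3). ∎

If the blocks are edge-free, linearity says that
$$\sum_{i\in I_s}d_i\check c_{ij}=c_{st}d_j\qquad(s\neq t,\ j\in I_t).\tag{2.1}$$
Then $d$ is a positive eigenvector on each component of $I_s\cup I_t$. By Perron–Frobenius, the folding is also isospectral.

**The standard unfolding.** This is the construction of [HP] in matrix form. Suppose that for each edge $e=\{s,t\}$ we are given a symmetric $0/1$ matrix $\mathsf E_e$, indexed by a finite set $\Pi_e$, with a positive eigenvector $u_e$ of eigenvalue $c_{st}$.

Put $\Pi=\prod_e\Pi_e$. On $S\times\Pi$, join $(s,p)$ to $(t,p')$ when $e=\{s,t\}$ is an edge, $p$ and $p'$ agree outside $e$, and $\mathsf E_e(p_e,p'_e)=1$. The weights $d_{(s,p)}=\prod_eu_e(p_e)$ satisfy (2.1). So this is a linear folding with a simply-laced unfolded graph.

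For a finite label $m$, take the adjacency matrix of the path on $m-1$ vertices. For an integer $c_{st}=n\ge2$, take the all-ones $n\times n$ matrix. We call the result the *standard unfolding*. It is equivariant under automorphisms of the datum.

**Proof of Corollary B from Theorem A.** In the unfolded Cartan matrix of [HP], $\check c_{(b,s),(b',t)}$ is zero if $s=t$, and otherwise is the coefficient of $b$ in $-b'r_{st}$. These are nonnegative integers, symmetric by Frobenius reciprocity. Since $\operatorname{FPdim}$ is a ring homomorphism, the weights $d_{(b,s)}=\operatorname{FPdim}(b)$ satisfy (2.1). So the folding is linear, isospectral and strong admissible.

Identify $\alpha_{(b,s)}$ with $b\alpha_s$. Then $w_{I_s}$ acts by $b'\alpha_t\mapsto b'\alpha_t-b'r_{st}\alpha_s$, which is the formula required of a realisation. By Lemma 2.1 this defines a faithful action of $W$. The main theorem of [HP] says that $\tilde\varphi=\Phi$, so Theorem A applies. ∎

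**Lemma 2.2.** Let $\Sigma$ act on a datum $\check S$ with all orbits spherical. Then the partition into orbits is a linear folding for a suitable datum on the set $S$ of orbits.

*Proof.* Let $V=\check V^\Sigma$, and let $D$ be averaging over $\Sigma$. Let $\alpha_s$ be the positive multiple of $\sum_{i\in I_s}\alpha_i$ with $\check B(\alpha_s,\alpha_s)=2$.

The isometry $w_{I_s}$ commutes with $\Sigma$, negates $\alpha_s$, and moves each vector of $V$ by a multiple of $\alpha_s$. So it commutes with $D$ and acts on $V$ as the reflection in $\alpha_s$.

It remains to check that the numbers $c_{st}=-\check B(\alpha_s,\alpha_t)\ge0$ form a datum. Any image of any $\alpha_s$ under a product of these reflections is a positive multiple of $D$ applied to a root. So its coordinates do not have mixed signs. Suppose $c_{st}=2\cos\vartheta$ with $0<\vartheta\le\pi/2$. For each $k\ge1$, one such image has coordinates $\sin k\vartheta/\sin\vartheta$ and $\sin(k+1)\vartheta/\sin\vartheta$. This forces $\pi/\vartheta\in\mathbb Z$. ∎

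## 3. Twists

Let $Q$ be a finite simple graph and $\Bbbk$ a field. Choose $\lambda_{ij}\in\Bbbk^\times$ for each ordered pair of adjacent vertices. Outside §7 one may take all $\lambda_{ij}=1$.

The zigzag algebra $Z$ has a basis consisting of orthogonal idempotents $e_i$ of degree $0$, elements $a_{ij}\in e_iZe_j$ of degree $1$ for adjacent $i,j$, and elements $x_i\in e_iZe_i$ of degree $2$. We set $a_{ij}a_{ji}=\lambda_{ij}x_i$. All other products of basis elements of positive degree vanish.

Regard $Z$ as a dg algebra with zero differential. Let $\mathcal D$ be the triangulated subcategory of its derived category generated by the right modules $P_i=e_iZ$. Since $\operatorname{Hom}^\bullet(P_i,P_j)=e_jZe_i$, each $P_i$ is a $2$-spherical object. We use two standard facts.

- $\mathcal D$ has a bounded t-structure whose heart $\mathcal H$ has finite length, with simple objects the $P_i$ [Sch]. We write $H^n$ for its cohomology functors.
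- The twist $\sigma_iX=\operatorname{Cone}(Xe_i\otimes P_i\to X)$ is an exact autoequivalence, with inverse $X\mapsto\operatorname{Cone}(X\to Xe_i\otimes P_i[2])[-1]$. The twists satisfy the braid relations of $Q$ up to isomorphism. Also $\sigma_iP_i\cong P_i[-1]$, and $\sigma_i\sigma_jP_i\cong P_j$ for adjacent $i,j$ [ST, §2; HK].

So the Artin group of $Q$ acts on isomorphism classes of objects. On the Grothendieck group, with $[P_i]=\alpha_i$, the twist $\sigma_i$ acts as the simple reflection $s_i$.

Let $\mathcal H_I$ be the Serre subcategory generated by the $P_i$ with $i\in I$. The cone of $X\to\sigma_iX$ is a sum of shifts of $P_i$. This has two consequences.

**(3.1)** For $j\ne i$, the multiplicity of $P_j$ in $H^n(\sigma_iX)$ equals its multiplicity in $H^nX$.

**(3.2)** For spherical $I$, there is a map $X\to\Delta_IX$ whose cone has all its cohomology in $\mathcal H_I$.

For $w$ in the Coxeter group of $Q$, put
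$$\mathcal T_w=\{M\in\mathcal H:\sigma_wM\in\mathcal H\},\qquad \mathcal F_w=\{M\in\mathcal H:\sigma_wM\in\mathcal H[-1]\}.$$
Clearly $w[M]\ge0$ on $\mathcal T_w$ and $w[M]\le0$ on $\mathcal F_w$.

**Lemma 3.1.**
1. $P_i\in\mathcal T_w$ if $w\alpha_i>0$, and $P_i\in\mathcal F_w$ otherwise.
2. $\sigma_w^{-1}$ preserves each $\mathcal D^{\le N}$, and $(\mathcal T_w,\mathcal F_w)$ is a torsion pair in $\mathcal H$. We write $F_wM$ for the largest quotient of $M$ in $\mathcal F_w$.
3. Let $I$ be spherical. If $w\in W_I$, then $\mathcal F_w\subseteq\mathcal H_I$. Moreover $\Delta_I\mathcal H_I=\mathcal H_I[-1]$, and $\mathcal T_{w_I}$ consists of the objects having no quotient $P_i$ with $i\in I$.
4. Let $X\in\mathcal D^{\le N}$. Then $\sigma_wX\in\mathcal D^{\le N}$ if and only if $H^NX\in\mathcal T_w$. In that case
$$[H^N\sigma_wX]=w\big([H^NX]-[F_wH^{N-1}X]\big).$$

*Proof.* (1) Suppose $w\alpha_i>0$, and induct on $\ell(w)$. If $w\ne1$, choose $j$ with $w\alpha_j<0$. Write $w=vu$ with $u\in W_{\{i,j\}}$ and $v$ shortest in its coset. By induction, $\sigma_v\mathcal H_{\{i,j\}}\subseteq\mathcal H$.

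Either $u=s_j$, or $i,j$ are adjacent and $u=s_is_j$. So $\sigma_uP_i$ is $P_i$, an extension of $P_j$ by $P_i$, or $P_j$. Hence $\sigma_wP_i\in\mathcal H$. If instead $w\alpha_i<0$, then $\sigma_wP_i\cong\sigma_{ws_i}P_i[-1]\in\mathcal H[-1]$.

(2) By (1), $\sigma_w\mathcal D^{\ge0}\subseteq\mathcal D^{\ge0}$ and $\sigma_w\mathcal D^{\le0}\subseteq\mathcal D^{\le1}$. Taking orthogonals gives $\sigma_w^{-1}\mathcal H\subseteq\mathcal D^{[-1,0]}$.

For $M\in\mathcal H$, apply $\sigma_w^{-1}$ to the truncation triangle of $\sigma_wM$. This gives a triangle $M'\to M\to M''$ with $M'\in\mathcal D^{[-1,0]}$ and $M''\in\mathcal D^{[0,1]}$. The long exact sequence puts both in $\mathcal H$, so $M'\in\mathcal T_w$ and $M''\in\mathcal F_w$. Also $\operatorname{Hom}(\mathcal T_w,\mathcal F_w)=0$, because $\operatorname{Hom}(\mathcal H,\mathcal H[-1])=0$.

(3) If $M\in\mathcal F_w$, then $w[M]\le0$ agrees with $[M]\ge0$ outside $I$. So $M\in\mathcal H_I$. For $i\in I$, the object $\Delta_IP_i[1]$ lies in $\mathcal H$ and its class is a simple root of $I$. Hence $\Delta_I[1]$ permutes these $P_i$. Thus $\mathcal F_{w_I}=\mathcal H_I$, and $\mathcal T_{w_I}$ is its left orthogonal.

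(4) Apply $\sigma_w$ to the triangle $\tau_{<N}X\to X\to H^NX[-N]$. We obtain $H^{N+1}\sigma_wX\cong H^1(\sigma_wH^NX)$ and an exact sequence
$$0\to H^1(\sigma_wH^{N-1}X)\to H^N\sigma_wX\to H^0(\sigma_wH^NX)\to0.$$
Since $H^1(\sigma_wM)\cong\sigma_wF_wM[1]$ for $M\in\mathcal H$, both claims follow. ∎

## 4. Spherical cells

In §§4–5 we fix a linear folding with $\check S$ simply-laced, and a subset $J\subseteq\check S$. Let $Q$ be the graph of $\check S$ together with a new vertex $*$, joined to every vertex outside $J$.

Put $V^+=V\oplus\mathbb R\alpha_*$ and $D\alpha_*=\alpha_*$. Define $c_{s*}\ge0$ by
$$Dw_{I_s}\alpha_*=\alpha_*+c_{s*}\alpha_s.$$
Then $c_{s*}=0$ exactly when $w_{I_s}$ fixes $\alpha_*$, that is, when $s\in J^\flat$. Set $B(\alpha_*,\alpha_s)=-c_{s*}$. The reflection formula now extends the action of $W$ to $V^+$, and $D$ remains equivariant. For $M\in\mathcal H$, write $\dim M=D[M]\in V^+$.

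The group $A$ acts on objects of $\mathcal D$ through $\Phi$. By Lemma 2.1, we may apply Lemma 3.1 to elements $w\in W$, and we omit $\varphi$ from the notation. Fix $N\ge0$ and put
$$X_g=gP_*,\qquad G=G_N=\{g\in A:X_g\in\mathcal D^{\le N}\},\qquad y(g)=\dim H^NX_g .$$
Connectedness refers to induced subgraphs of the Cayley graph with edges $\{g,\sigma_sg\}$. The empty set counts as connected.

Let $T$ be spherical. Order each coset $A_Tg$ by declaring $g_1\le g_2$ when $g_2g_1^{-1}\in A_T^+$. We use the following facts from [BS, De]. This order is a lattice with finite intervals. Left multiplication by $\Delta_T$ is an automorphism of it. We have $\sigma_sg\vee\sigma_tg=\Delta_{\{s,t\}}g$, and $\sigma_wg\le\Delta_Tg$ for $w\in W_T$.

A **cell** of spherical type $T$ is a nonempty set $\mathcal C=A_Tg\cap G$.

**Lemma 4.1.** A cell is downward closed in its coset, connected, and closed under joins.

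*Proof.* It is downward closed by Lemma 3.1(2). It is connected because any two elements have a common lower bound.

Suppose $g,\sigma_sg,\sigma_tg\in\mathcal C$. By Lemma 3.1(3,4), $H^NX_g$ has no quotient $P_i$ with $i\in I_s\cup I_t$. By the same lemma, $\Delta_{\{s,t\}}g\in\mathcal C$.

Now let $g_1,g_2\in\mathcal C$. On the finite set $\mathcal C\cap[g_1\wedge g_2,\,g_1\vee g_2]$, the relation $g\to\sigma_sg$ is terminating and, by the previous paragraph, locally confluent. Every element is reachable from $g_1\wedge g_2$. By Newman's lemma, $g_1$ and $g_2$ have a common upper bound in this set. It must be $g_1\vee g_2$. ∎

By (3.1), the coordinates of $y$ outside $T$ are constant on $\mathcal C$. Let $h_{\mathcal C}\in V^+$ be the unique vector that has these coordinates and satisfies $B(h_{\mathcal C},\alpha_t)=0$ for all $t\in T$. It is fixed by $W_T$. For $g\in\mathcal C$ put
$$\delta(g)=y(g)-h_{\mathcal C}\in V_T .$$
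Call $g$ **low** in $\mathcal C$ if $\delta(g)$ has a negative coordinate. Let $L(\mathcal C)$ be the set of low elements.

**Proposition 4.2.** Let $\mathcal C$ be a cell of type $T$.
1. $L(\mathcal C)$ is connected.
2. Let $\mathcal C_1\subseteq\mathcal C$ be a cell of type $T_1\subseteq T$ with $h_{\mathcal C_1}=h_{\mathcal C}$. If $L(\mathcal C_1)$ is empty, so is $L(\mathcal C)$.

To prove this, we cover $\mathcal C$ by copies of the Coxeter complex of $W_T$. Put $\mathcal C'=\Delta_T^{-1}\mathcal C$. This set is also downward closed and closed under joins. If $b\in\mathcal C'$, then $\sigma_wb\in\mathcal C$ for all $w\in W_T$.

Write any $\xi\in V_T^*$ as a composite $\xi=\theta w$, where $w\in W_T$ and $\theta$ is *dominant*, meaning $\theta(\alpha_t)\ge0$ for all $t\in T$. Put $K(\theta)=\{t\in T:\theta(\alpha_t)=0\}$. Then $\theta$ is unique, and $w$ is unique up to left multiplication by $W_{K(\theta)}$. For $b\in\mathcal C'$ define
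$$R_b(\xi)=A_{K(\theta)}\sigma_wb\cap G,\qquad f_b(\xi)=\theta(\delta(\sigma_wb)).$$
The cell $R_b(\xi)$ does not depend on the choice of $w$. The function $\theta\circ\delta$ is constant on it, so $f_b(\xi)$ is well defined too.

If $\xi'=\theta'w$ is close enough to $\xi$, then $\xi=\theta w$ with the same $w$, and $K(\theta')\subseteq K(\theta)$. Hence
$$R_b(\xi')\subseteq R_b(\xi)\quad\text{for all $\xi'$ near $\xi$.}\tag{4.1}$$

**Lemma 4.3.** Let $b\in\mathcal C'$, and let $M_b$ be the largest quotient of $H^{N-1}X_b$ lying in $\mathcal H_{I_T}$.
1. $f_b(\xi)=\max_U\xi(\delta(b)-\dim U)$, where $U$ runs over the quotients of $M_b$. In particular $f_b$ is convex and continuous.
2. Suppose $b'=\sigma_sb\in\mathcal C'$ with $s\in T$, and $\xi(\alpha_s)\ge0$. Then
$$R_{b'}(\xi)=R_b(\xi s),\qquad f_{b'}(\xi)=f_b(\xi s)\le f_b(\xi).$$

*Proof.* (1) Write $\xi=\theta w$. By Lemma 3.1(3), the object $F=F_wH^{N-1}X_b$ equals $F_wM_b$. By Lemma 3.1(4),
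$$f_b(\xi)=\xi(\delta(b)-\dim F).$$
On $\mathcal H_{I_T}$, the function $\xi\circ\dim$ is nonnegative on objects of $\mathcal T_w$ and nonpositive on objects of $\mathcal F_w$.

Let $U$ be a quotient of $M_b$. The kernel of $U\to F_wU$ lies in $\mathcal T_w$. The kernel of the surjection $F\to F_wU$ lies in $\mathcal F_w$. Therefore
$$\xi(\dim U)\ge\xi(\dim F_wU)\ge\xi(\dim F).$$

(2) We can write $\xi=\theta w$ with $w\alpha_s>0$. This is automatic if $\xi(\alpha_s)>0$, and if $\xi(\alpha_s)=0$ we may replace $w$ by $ws$. Then $\sigma_wb'=\sigma_{ws}b$, which gives both equalities.

By (3.2) there is a triangle $X_b\to X_{b'}\to C$ in which $C$ has cohomology in $\mathcal H_{I_s}$. The object $\sigma_sC$ is the cone of a map $X_{b'}\to X_{\sigma_sb'}$. As $b'\in\mathcal C'$, both terms lie in $\mathcal D^{\le N}$, so $\sigma_sC\in\mathcal D^{\le N}$. Since $\sigma_s\mathcal H_{I_s}=\mathcal H_{I_s}[-1]$, it follows that $C\in\mathcal D^{\le N-1}$.

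By Lemma 3.1(1), $\sigma_w\mathcal H_{I_s}\subseteq\mathcal H$. Hence $\sigma_wC\in\mathcal D^{\le N-1}$, and $H^N\sigma_wX_b\to H^N\sigma_wX_{b'}$ is surjective. Thus $y(\sigma_wb')\le y(\sigma_wb)$. Subtracting $h_{\mathcal C}$ and applying $\theta$ gives the inequality. ∎

**Proof of Proposition 4.2(1).** For $b\in\mathcal C'$ put
$$\Lambda_b=\bigcup_{f_b(\xi)<0}R_b(\xi)\subseteq L(\mathcal C).$$
This set is connected, because each $R_b(\xi)$ is connected, the set $\{f_b<0\}$ is convex, and (4.1) holds.

The sets $\Lambda_b$ cover $L(\mathcal C)$. Indeed, if $\delta_t(g)<0$, take $b=\Delta_T^{-1}g$ and $\xi=\theta w_T$, where $\theta$ is the $t$-th coordinate function.

Suppose $f_b(\eta)<0$ and $b'=\sigma_sb\in\mathcal C'$. Choose $\xi\in\{\eta,\eta s\}$ with $\xi(\alpha_s)\ge0$. By Lemma 4.3(2),
$$f_{b'}(\xi)=f_b(\xi s)\le f_b(\eta)<0,$$
and $R_{b'}(\xi)=R_b(\xi s)$ lies in $\Lambda_b\cap\Lambda_{b'}$.

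So if $\Lambda_b\neq\emptyset$ and $b\le b''\in\mathcal C'$, then $\Lambda_{b''}$ is nonempty and lies in the same component of $L(\mathcal C)$ as $\Lambda_b$. Since $\mathcal C'$ is closed under joins, there is at most one component. ∎

**Proof of Proposition 4.2(2).** We induct on $|T|$. Suppose that $L(\mathcal C_1)=\emptyset$ but $L(\mathcal C)\ne\emptyset$. Call $\xi$ *stuck for $b$* if $f_b(\xi)=0$ and $R_b(\xi)\cap L(\mathcal C)=\emptyset$. A stuck $\xi$ is nonzero, since $R_b(0)=\mathcal C$.

Some $b$ has a stuck functional: take $g\in\mathcal C_1$, $b=\Delta_T^{-1}g$, and $\xi=\theta w_T$ with $K(\theta)=T_1$.

If $\xi$ is stuck for $b$, then $f_b\ge0$ near $\xi$ by (4.1). By convexity $f_b\ge0$ everywhere, so $\Lambda_b=\emptyset$.

It suffices to prove the following claim: *if $b$ has a stuck functional and $b'=\sigma_sb\in\mathcal C'$, then $b'$ has one.* Indeed, choose $b_1$ with $\Lambda_{b_1}\ne\emptyset$. Then $\Lambda_{b\vee b_1}$ is empty by the claim, and nonempty by the proof of (1).

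Fix such $b$ and $b'$. Since $f_b\ge0$, the set $\mathcal Z=f_b^{-1}(0)$ is a convex cone.

*Step 1: the functionals stuck for $b$ form an open and closed subset of $\mathcal Z\setminus\{0\}$.*

Openness follows from (4.1). For closedness, let $\xi=\theta w\in\mathcal Z\setminus\{0\}$, and let $\xi'=\theta'w$ be stuck and close to $\xi$. The element $g=\sigma_wb$ is not low and $\theta'(\delta(g))=0$. Hence $\delta(g)\in V_{K(\theta')}$. It follows that both cells $R_b(\xi')\subseteq R_b(\xi)$ have associated vector $h_{\mathcal C}$.

The smaller cell has no low element, and the larger has type $K(\theta)\ne T$. By induction the larger has no low element. So $\xi$ is stuck.

*Step 2: some $\eta$ with $\eta(\alpha_s)\le0$ is stuck for $b$.*

Let $\xi$ be stuck, and assume $\xi(\alpha_s)>0$. We show that $\xi s$ is stuck. By Lemma 4.3(2), $0\le f_b(\xi s)\le f_b(\xi)=0$. So the segment $[\xi,\xi s]$ lies in $\mathcal Z$. If it avoids $0$, Step 1 applies.

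Otherwise $\xi s=-\xi$. Then $\xi$ is a positive multiple of $B(\cdot,\alpha_s)$, and $f_b(\pm\xi)=0$. By Lemma 4.3(1), $\xi(\dim U)$ is the same for all quotients $U$ of $M_b$. Taking quotients along a composition series, we find that $\xi(\alpha_t)=0$ for every $t$ in the support $T_0$ of $\dim M_b$. So $s\notin T_0$, and $s$ commutes with $T_0$.

On the annihilator of $V_{T_0}$ in $V_T^*$, the function $f_b$ is linear and nonnegative, hence zero. If this annihilator has dimension at least $2$, then $\xi$ and $-\xi$ are joined in $\mathcal Z\setminus\{0\}$, and Step 1 applies.

In the remaining case $T=T_0\sqcup\{s\}$. Then $\xi$ is dominant, and
$$R_b(\xi)=A_{T_0}b\cap G,\qquad R_b(\xi s)=\sigma_sA_{T_0}b\cap G.$$
Let $g\in R_b(\xi s)$. We have $\delta_s(g)=0$, since $f_b(\xi s)=0$. The other coordinates of $\delta(g)$ equal those of $\delta(\sigma_s^{-1}g)$. They are nonnegative because $\sigma_s^{-1}g\in R_b(\xi)$. So $\xi s$ is stuck.

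For $\eta$ as in Step 2, Lemma 4.3(2) shows that $\eta s$ is stuck for $b'$. This proves the claim. ∎

## 5. Peak reduction

Call $v\in V^+$ **subharmonic** if $B(v,\alpha_s)\le0$ for every $s\in S$. Explicitly,
$$2v_s\le\sum_{t\in S\cup\{*\}}c_{st}v_t\qquad(s\in S).$$
The zero vector is subharmonic, and so is the coordinatewise supremum of any nonempty family of subharmonic vectors that is bounded above. Hence, for $g\in G$, there is a greatest subharmonic vector $z(g)\le y(g)$. It satisfies $z(g)\ge0$ and $z_*(g)=y_*(g)$.

The **height** of $g$ is the sum of the coordinates of $z(g)$. Put
$$T(g)=\{s\in S:z_s(g)<y_s(g)\}.$$

**Lemma 5.1.**
1. $T(g)$ is spherical, and the cell $\mathcal C_g=A_{T(g)}g\cap G$ has $h_{\mathcal C_g}=z(g)$.
2. If $g$ lies in a cell $\mathcal C$ of type $T$, then $z(g)\le h_{\mathcal C}$. If $h_{\mathcal C}$ is subharmonic, equality holds exactly when $g\notin L(\mathcal C)$, and then $T(g)\subseteq T$.
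3. Each edge $\{g,\sigma_sg\}$ of $G$ lies in a cell $\mathcal C$ whose type contains $s$ and for which $h_{\mathcal C}$ equals $z(g)$ or $z(\sigma_sg)$.
4. Only finitely many heights lie below any given bound.

*Proof.* (1) Suppose $T(g)$ is not spherical. By Perron–Frobenius, the matrix $(c_{st})_{s,t\in T(g)}$ has a nonzero eigenvector $v\ge0$ with eigenvalue at least $2$. Extended by zero, $v$ is subharmonic. Then $z(g)+\varepsilon v$ contradicts maximality for small $\varepsilon>0$.

Similarly, if $B(z(g),\alpha_s)<0$ for some $s\in T(g)$, then $z(g)+\varepsilon\alpha_s$ contradicts maximality. So $z(g)=h_{\mathcal C_g}$.

(2) The vector $u=h_{\mathcal C}-z(g)$ is nonnegative outside $T$, and $B(u,\alpha_t)\ge0$ for $t\in T$. Hence $(2-c_T)u|_T\ge0$, where $c_T=(c_{st})_{s,t\in T}$. Since $c_T$ has spectral radius less than $2$, the matrix
$$(2-c_T)^{-1}=\sum_{k\ge0}2^{-k-1}c_T^k$$
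is nonnegative. So $u\ge0$.

If $h_{\mathcal C}$ is subharmonic, then $z(g)=h_{\mathcal C}$ exactly when $h_{\mathcal C}\le y(g)$. In that case $T(g)$ is the support of $\delta(g)$.

(3) Put $g'=\sigma_sg$. If $s\in T(g)$, take $\mathcal C_g$. If $s\in T(g')$, take $\mathcal C_{g'}$. Otherwise let $\kappa=\sum_tc_{st}y_t(g)=\sum_tc_{st}y_t(g')$. Then
$$2y_s(g)=2z_s(g)\le\sum_tc_{st}z_t(g)\le\kappa,$$
and likewise for $g'$. On the other hand, Lemma 3.1(3,4) gives $y(g')=sy(g)+\tau\alpha_s$ with $\tau\ge0$. So $y_s(g)+y_s(g')\ge\kappa$.

All these inequalities are therefore equalities. Thus $B(z(g),\alpha_s)=0$, and $c_{st}=0$ for all $t\in T(g)$. So $T(g)\cup\{s\}$ is spherical, and the cell of this type through $g$ works.

(4) By (1), $z(g)$ is determined by $T(g)$ and by its coordinates outside $T(g)$. These coordinates are nonnegative integer combinations of $1$ and the finitely many weights $d_i>0$. ∎

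Call $g\in G$ **terminal** if $L(\mathcal C_g)=\emptyset$. For example, $g$ is terminal if $y(g)$ is subharmonic, since then $T(g)=\emptyset$.

**Proposition 5.2.** Two terminal elements in the same component of $G$ are joined by a path in $G$ on which $z$ is constant.

*Proof.* Consider an edge $\{g,g'\}$ of $G$ in which $g$ has height $\mu$ and $g'$ has height at most $\mu$. Let $\mathcal C$ be its cell from Lemma 5.1(3). Lemma 5.1(2) and Proposition 4.2 give the following.

- $h_{\mathcal C}=z(g)$, and $L(\mathcal C)$ is a connected set of elements of height less than $\mu$.
- $L(\mathcal C_g)\subseteq L(\mathcal C)$, and $g$ is terminal exactly when $L(\mathcal C)=\emptyset$.
- If $g'$ has height less than $\mu$, then $g'\in L(\mathcal C)$. Otherwise $z(g')=z(g)$, and the previous point applies to $g'$ as well.

Choose a path $g_0,\dots,g_n$ between the two terminal elements that minimises first the maximal height $\mu$, and then the number of vertices of height $\mu$. This is possible by Lemma 5.1(4). Let $g_i,\dots,g_j$ be a maximal run of vertices of height $\mu$. Then $z$ is constant on the run, and either all or none of its vertices are terminal.

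Suppose none is terminal. Then $0<i$ and $j<n$. For $i-1\le k\le j$, let $\mathcal C^k$ be the cell of the edge $\{g_k,g_{k+1}\}$. The sets $L(\mathcal C^k)$ are connected and lie below height $\mu$. Consecutive sets $L(\mathcal C^{k-1})$ and $L(\mathcal C^k)$ both contain the nonempty set $L(\mathcal C_{g_k})$. The first contains $g_{i-1}$ and the last contains $g_{j+1}$. So the run can be bypassed below height $\mu$, contradicting minimality.

Thus all vertices of the run are terminal. A terminal vertex has no neighbour of smaller height, so the run is the whole path. ∎

We now let $N$ vary.

**Proposition 5.3.**
1. $G_N$ is connected for every $N\ge0$.
2. If $N\ge1$ and $g$ is terminal in $G_N$, then $\Delta_{T(g)}^{-1}g\in G_{N-1}$.
3. If $g$ is terminal in $G_0$, then $g\in A_{J^\flat}$.

*Proof.* Let $N\ge1$, and suppose $g\in G_N$ has $z(g)=0$. Then $H^NX_g\in\mathcal H_{I_{T(g)}}$. By Lemma 3.1(2,3), the element $g^-=\Delta_{T(g)}^{-1}g$ lies in $G_{N-1}$. Elements of $G_{N-1}$ have $y=0$, so they are terminal in $G_N$ and satisfy $g^-=g$.

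Suppose two elements of $G_{N-1}$ are joined in $G_N$. By Proposition 5.2 they are joined by a path on which $z=0$. Let $\{g,g'\}$ be an edge of this path, with cell $\mathcal C$. By Lemma 5.1(2), the type of $\mathcal C$ contains $T(g)$ and $T(g')$. So $g^-$ and $g'^-$ lie in $\mathcal C\cap G_{N-1}$. This is a cell at level $N-1$, hence connected. Therefore the two elements are joined in $G_{N-1}$.

Every finite path in the Cayley graph lies in some $G_N$. Descending induction now gives (1).

For (2), Proposition 5.2 and (1) give $z(g)=z(1)=0$, so the first paragraph applies.

For (3), note that at level $0$ the identity is terminal, with $z(1)=y(1)=\alpha_*$. So $1$ and $g$ are joined by a path on which $z=\alpha_*$. If an edge of this path has label $s$, Lemma 5.1(3) gives $B(\alpha_*,\alpha_s)=0$. That is, $s\in J^\flat$. ∎

## 6. Proofs of Theorems A(1), D and C

**Proposition 6.1.** In the setting of §4:
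1. The stabiliser in $A$ of the isomorphism class of $P_*$ is $A_{J^\flat}$.
2. If $g\in A$ permutes the isomorphism classes of the $P_i$ with $i\in\check S$, then $g=1$.

*Proof.* (1) The twists $\sigma_i$ with $i\in J$ fix $P_*$, so $A_{J^\flat}$ fixes it. Conversely, if $X_g\cong P_*$, then $g\in G_0$ and $y(g)=\alpha_*$. So $g$ is terminal, and Proposition 5.3(3) applies.

(2) The $P_i$ with $i\in\check S$ generate the category associated with the graph of $\check S$, whatever $J$ is. So we may take $J=\emptyset$. Put $X=X_g$. The hypothesis gives
$$\operatorname{Hom}(P_i,X[n])=0=\operatorname{Hom}(X,P_i[n])\qquad(i\in\check S,\ n\ne1).$$
By (3.1), $P_*$ occurs exactly once in the cohomology of $X$, in degree $0$.

Let $n\ge0$ be the top degree of $X$. Then $\operatorname{Hom}(H^nX,P_i)=\operatorname{Hom}(X,P_i[-n])=0$. So the only simple quotient of $H^nX$ is $P_*$, and $n=0$. Dually, the bottom degree is $0$ and the only simple subobject of $X$ is $P_*$. As $P_*$ occurs once, $X\cong P_*$. Now apply (1). ∎

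**Proof of Theorem A(1).** The inclusion $A_{J^\flat}\subseteq\Phi^{-1}(\check A_J)$ is clear. For the converse, compose with the standard unfolding of $\check S$ and replace $J$ by $J\times\Pi$. This leaves $J^\flat$ unchanged, so we may assume that $\check S$ is simply-laced. If $\Phi(g)\in\check A_J$, then $g$ fixes $P_*$. Hence $g\in A_{J^\flat}$. ∎

**Proof of Theorem D.** Give the Coxeter graph the datum with $c_{st}=2$ whenever $m_{st}=\infty$. Theorem A(1), applied to the standard unfolding, embeds $A$ in a simply-laced Artin group. Faithfulness is Proposition 6.1(2) for the trivial folding.

For the word problem, use the standard unfolding with $J=\emptyset$ and $\Bbbk=\mathbb F_2$. From a word for $g$, the cone formulas compute $X_g$ as a finite-dimensional dg module. Morphisms $P_*\to X_g$ are represented by the finitely many degree-zero cocycles in $X_ge_*$. By Proposition 6.1(1), $g=1$ exactly when one of them is a quasi-isomorphism. This is decidable by linear algebra. ∎

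**Proof of Theorem C.** Use the same datum. Let $A'$ be the subgroup generated by the $\Delta_O$. Apply Lemma 2.2 and Theorem A(1) to the union of the spherical orbits. This shows that $A'$ is an Artin group on these generators. It remains to prove $A^\Sigma\subseteq A'$.

First let $T$ be spherical and $\Sigma$-stable. A nontrivial fixed element of $A_T^+$ is divisible by some $\sigma_s$, hence by the least common multiple $\Delta_{\Sigma s}$ of its orbit. By induction on length it lies in $A'$. Multiplying by powers of $\Delta_T$, we obtain the known inclusion $A_T^\Sigma\subseteq A'$.

Now use the standard unfolding with $J=\emptyset$ and all $\lambda_{ij}=1$. The group $\Sigma$ acts on $Z$, fixes $P_*$ and preserves the weights. So all constructions of §§4–5 are equivariant. Let $g\in A^\Sigma\cap G_N$. Then $T(g)$ and $\mathcal C=\mathcal C_g$ are $\Sigma$-stable.

Suppose $g$ is not terminal. Choose $b_1\in\mathcal C'$ with $\Lambda_{b_1}\ne\emptyset$, and let $b$ be the join of its $\Sigma$-orbit. Then $b\in\mathcal C'$ is fixed, and $\Lambda_b\ne\emptyset$ by the proof of Proposition 4.2(1). The function $f_b$ is convex and invariant, so by averaging it is negative at some fixed $\xi$.

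Write $\xi=\theta w$ with $w$ shortest. By uniqueness, $w$ is fixed. So $\sigma_wb$ is a fixed low element of $\mathcal C$. It has smaller height than $g$, and it lies in $A_{T(g)}^\Sigma\, g\subseteq A'g$.

By Lemma 5.1(4), repeating this step leads to a terminal element of $A'g$. If $N\ge1$, Proposition 5.3(2) then gives an element of $A'g\cap G_{N-1}$. Eventually we reach an element of $A'g$ that is terminal in $G_0$. By Proposition 5.3(3), this element is $1$. ∎

## 7. Isospectral foldings

An isospectral folding need not have global weights, because the eigenvectors on different components may be incompatible. We compare it with a linear folding, using the Temperley–Lieb calculus on a graph [Jo].

**Proof of Theorem A(2).** Compose with the standard unfolding of $\check S$. If $u$ is a positive eigenvector on a component of $I_s\cup I_t$, then $(i,p)\mapsto u_i\prod_eu_e(p_e)$ is a positive eigenvector above it, with the same eigenvalue. So the composite is isospectral, and we may assume that $\check S$ is simply-laced.

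Let $Q$ be its graph and $\Bbbk=\mathbb R$. For adjacent $i\in I_s$ and $j\in I_t$, put $\lambda_{ij}=(u_j/u_i)^{1/2}$, where $u$ is a positive eigenvector on their component of $I_s\cup I_t$. Then
$$\lambda_{ij}\lambda_{ji}=1,\qquad\sum_{j\in I_t,\ j\sim i}\lambda_{ij}^2=c_{st}.\tag{7.1}$$

Put $\epsilon_s=\sum_{i\in I_s}e_i$ and $\mathbf 1_s=\bigoplus_{i\in I_s}\mathbb Re_i$. For $s\ne t$ put $E_{st}=\epsilon_sZ\epsilon_t$. Unadorned tensor products below are over the degree-zero part of $Z$, and we declare the bases of paths to be orthonormal.

Define the *cap* $E_{st}\otimes E_{ts}\to\mathbf 1_s$ by $a_{ij}\otimes a_{jk}\mapsto\delta_{ik}\lambda_{ij}e_i$. Let the *cup* be its transpose. By (7.1), cups and caps satisfy the zigzag identities, and a circle separating regions coloured $s$ and $t$ has value $c_{st}$. So every closed planar diagram evaluates to a number that depends only on the diagram and the datum on $S$.

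The generator $\sigma_s$ acts by tensoring over $Z$ with the cone of the multiplication map $Z\epsilon_s\otimes\epsilon_sZ\to Z$. Its inverse acts by tensoring with the shifted cone of the bimodule map $Z\to Z\epsilon_s\otimes\epsilon_sZ[2]$ given by
$$e_i\mapsto\begin{cases}e_i\otimes x_i+x_i\otimes e_i,&i\in I_s,\\ \sum_{j\in I_s,\ j\sim i}\lambda_{ij}\,a_{ij}\otimes a_{ji},&i\notin I_s.\end{cases}$$

Fix a word for $g\in A$, and fix $s,t\in S$. Using these bimodules, form the complex
$$Y=g(\epsilon_tZ)\otimes_Z\mathbf 1_s,$$
where elements of positive degree act on $\mathbf 1_s$ by zero. The functor $-\otimes_Z\mathbf 1_s$ sends $P_j$ to a line in degree $0$ if $j\in I_s$, and to zero otherwise. So for $i\in I_t$ and $j\in I_s$, the dimension of $e_iH^n(Y)e_j$ is the multiplicity of $P_j$ in $H^n(gP_i)$.

Expand the cones, using $\epsilon_rZ\epsilon_r\cong\mathbf 1_r\oplus\mathbf 1_r[-2]$. Each $Y^n$ becomes a direct sum of spaces $E_{tt_1}\otimes\dots\otimes E_{t_ks}$. Each entry of the differential $\partial$ is an integer combination of identities, caps and cups. The list of summands and entries depends only on the word and on $s,t$, not on the folding.

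Let $\Box=\partial\partial^{\mathsf T}+\partial^{\mathsf T}\partial$ on $Y^n$. It is positive semidefinite, with kernel isomorphic to $H^n(Y)$. For $i\in I_t$ and an endomorphism $F$ of $Y^n$, put
$$\operatorname{tr}_iF=\sum_{p=(i_0,\dots,i_l)}\ \prod_{r<l}\lambda_{i_ri_{r+1}}^2\ \langle Fp,p\rangle,$$
where $p$ runs over the basis paths of $Y^n$ with $i_0=i$.

If $F$ is a diagram from one summand to itself, $\operatorname{tr}_iF$ is the value of its closure on the right. Hence the numbers $\operatorname{tr}_i\Box^k$, for $k\ge0$, depend neither on $i$ nor on the folding. The same is therefore true of
$$\lim_{r\to\infty}\operatorname{tr}_i\,e^{-r\Box}.$$
This limit is the weighted trace of the orthogonal projection onto $\ker\Box$. The weights are positive, so it vanishes exactly when $e_iH^n(Y)=0$. Thus the vanishing of $H^n(Y)$ is the same for all simply-laced isospectral foldings over the datum $S$.

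Now suppose $\Phi(g)=1$. Then $H^n(Y)=0$ unless $n=0$ and $s=t$. Pass to the linear folding constructed in §2, taking for $\mathsf E_e$ the adjacency matrix of one component over $e$. It is simply-laced and isospectral over the same datum, so the same vanishing holds there.

In that folding, therefore, $gP_i\in\mathcal H_{I_t}$ for every $i\in I_t$. This subcategory is semisimple because $I_t$ contains no edge, and $gP_i$ is indecomposable. So $g$ permutes the $P_i$. Proposition 6.1(2), which holds for any choice of the $\lambda_{ij}$, gives $g=1$. ∎

## References

- [BKT] P. Baumann, J. Kamnitzer, P. Tingley, *Affine Mirković–Vilonen polytopes*, Publ. Math. IHÉS 120 (2014).
- [BS] E. Brieskorn, K. Saito, *Artin-Gruppen und Coxeter-Gruppen*, Invent. Math. 17 (1972).
- [BT] C. Brav, H. Thomas, *Braid groups and Kleinian singularities*, Math. Ann. 351 (2011).
- [Ca] A. Castella, *Admissible submonoids of Artin–Tits monoids*, arXiv:0804.0704.
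- [Cr1] J. Crisp, *Injective maps between Artin groups*, in Geometric Group Theory Down Under, de Gruyter, 1999.
- [Cr2] J. Crisp, *Symmetrical subgroups of Artin groups*, Adv. Math. 152 (2000).
- [De] P. Deligne, *Les immeubles des groupes de tresses généralisés*, Invent. Math. 17 (1972).
- [Go] E. Godelle, *Morphismes injectifs entre groupes d'Artin–Tits*, Algebr. Geom. Topol. 2 (2002).
- [HK] R. S. Huerfano, M. Khovanov, *A category for the adjoint representation*, J. Algebra 246 (2001).
- [HL] E. Heng, A. Licata, *Stability conditions and Artin–Tits groups*, arXiv:2412.15919.
- [HP] E. Heng, L. Paris, *Representations of Coxeter groups over fusion rings and hyperplane complements*, arXiv preprint, November 2025.
- [IUU] A. Ishii, K. Ueda, H. Uehara, *Stability conditions on $A_n$-singularities*, J. Differential Geom. 84 (2010).
- [Jo] V. F. R. Jones, *The planar algebra of a bipartite graph*, in Knots in Hellas '98, World Scientific, 2000.
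- [JV] O. Jones, N. Vaskou, *Fixed subgroups in Artin groups*, arXiv:2407.11839.
- [KS] M. Khovanov, P. Seidel, *Quivers, Floer cohomology, and braid group actions*, J. Amer. Math. Soc. 15 (2002).
- [Sch] O. Schnürer, *Perfect derived categories of positively graded DG algebras*, Appl. Categ. Structures 19 (2011).
- [ST] P. Seidel, R. Thomas, *Braid group actions on derived categories of coherent sheaves*, Duke Math. J. 108 (2001).
- [vdL] H. van der Lek, *The homotopy type of complex hyperplane complements*, thesis, Nijmegen, 1983.
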